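\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\Lap}{\Delta_{\mathbb H}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}

\title[Residual dimension of sphere packings]{Tubular zeta functions and the residual dimension of sphere packings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Residual set, exponent of a packing, Apollonian packing, fractal spray, tubular zeta function, packing density.}

\begin{document}

\begin{abstract}
Remove disjoint open balls of arbitrary radii from a cube in $\R^n$, and let $d_n$ be the infimum of the possible Hausdorff dimensions of what remains. Larman proved in the 1960s that $d_n\ge n-0.97$. We regard a packing as a fractal spray and use the factorization of its tubular zeta function to determine $n-d_n$ up to a factor $O(n)$. For large $n$ it lies between $\Delta_n/9$ and $125\,n\Delta_n$, where $\Delta_n$ is the optimal packing density of congruent balls. In the plane we raise Larman's bound from $1.03$ to $1.28$; the conjectured value $1.3057\ldots$ is not reached. The same estimates hold for the least exponent of convergence of a complete packing.
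\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

This paper estimates how thin a set can be left over when a cube is filled with disjoint balls. Let $n\ge2$ and $Q=(0,1)^n$. A \emph{packing} is a family of pairwise disjoint open balls $B_j=B(c_j,r_j)\subseteq Q$. Its \emph{residual set} is
\begin{equation}
K=\overline Q\setminus\bigcup\nolimits_jB_j,
\end{equation}
and the packing is \emph{complete} if $K$ has volume zero. Its \emph{exponent} is $\inf\{s:\sum_jr_j^s<\infty\}$. We write $d_n$ for the infimum of $\dim_HK$ over all packings, and $e_n$ for the infimum of the exponent over all complete packings.

The problem of finding these numbers goes back to Melzak \cite{Mel}, Wilker \cite{Wil} and Larman. To our knowledge, the following estimate has not been improved in any dimension.

\begin{theorem}[Larman \cite{La1,La2,La3}]
For every $n\ge2$, one has $e_n\ge d_n\ge n-0.97$.
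\end{theorem}

This leaves open even whether $n-d_n$ tends to $0$. In the plane, the long-standing conjecture is that the Apollonian packing is optimal. Boyd \cite{Boy} showed that the exponent and the residual dimension of that packing agree, and their common value is $1.3056867\ldots$ \cite{McM,VW}. Those results use the recursive structure of one particular packing and give no lower bound for others. The analogous problem for oppositely oriented equilateral triangles in a triangle was solved by Eggleston \cite{Egg}.

\subsubsection*{The main results}
Let $\Delta_n$ be the greatest density of a packing of $\R^n$ by congruent balls. In high dimensions, we show that the two packing problems are equivalent up to a factor linear in $n$.

\begin{theorem}\label{thm:high}
For all sufficiently large $n$,
\begin{equation}
\tfrac19\,\Delta_n\le n-e_n\le n-d_n\le125\,n\,\Delta_n.
\end{equation}
\end{theorem}

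By the bounds for $\Delta_n$ of Klartag \cite{Kla} and of Kabatiansky and Levenshtein \cite{KL}, it follows that
\[
c\,n^22^{-n}\le n-d_n\le2^{-(0.599+o(1))n}.
\]
The proof of Theorem~\ref{thm:high} uses our second result, which holds in every dimension.

\begin{theorem}\label{thm:low}
For every $n\ge2$, one has $e_n\ge d_n\ge n-0.72$. In particular, the residual set of every disc packing has Hausdorff dimension at least $1.28$.
\end{theorem}

Theorem~\ref{thm:low} removes nine tenths of the gap between $1.03$ and the Apollonian value. It does not prove the planar conjecture.

\subsubsection*{Strategy for obtaining the bounds}
We start from an idea of Lapidus and Pearse \cite{LP}. If the complement of a fractal is tiled by scaled copies of a \emph{generator}, then the Mellin transform of its tube volume is the product of the \emph{scaling zeta function} $\sum_jr_j^s$ and an explicit factor belonging to the generator. In \cite{LP} the scaling zeta function is known, and the tube volume is computed from it. For an arbitrary packing neither is known. However, balls of a given size can occupy only a fraction $O(\Delta_n)$ of a tube of comparable width. The factorization turns this fact into an estimate of the scaling zeta function by a small multiple of itself, which gives Theorem~\ref{thm:high}.

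In the plane $\Delta_2$ is not small, and the tube of a single generator no longer suffices. We treat the width of the tube as the height in hyperbolic space $\HH$, and work with the distances to the \emph{two} nearest generators. From these we build a subsolution of an eigenvalue equation. The link between positive eigenfunctions on $\HH$ and Hausdorff dimension comes from Patterson--Sullivan theory \cite{Su1,Su2}, although no group acts here. Tangent generators are compared with separated ones through the sign of a mixed second derivative, as in Slepian's inequality \cite{Sle}. Tangent configurations play a similar extremal role in the volume estimates of Miyamoto \cite{Miy}.

\subsubsection*{Outline}
\S\ref{sec:zeta} introduces the zeta functions of a packing. \S\ref{sec:gen} constructs the subsolution, and \S\ref{sec:plane} derives Theorem~\ref{thm:low} from it. \S\ref{sec:high} proves the last inequality of Theorem~\ref{thm:high}. The first inequality comes from an example in \S\ref{sec:ex}, and \S\ref{sec:rem} describes what remains open. Appendix~\ref{app} verifies the properties of one explicit function. No step requires a computer.

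\section{Packings and their zeta functions}\label{sec:zeta}

We write $|A|$ for the volume of $A$, $\kappa_n$ for the volume of the unit ball, and $D(x)=\operatorname{dist}(x,K)$. Both $\partial Q$ and every $\partial B_j$ lie in $K$. Hence $D(x)=\operatorname{dist}(x,\partial B_j)$ on $B_j$.

\subsection{The scaling and tubular zeta functions}
In the language of \cite{LP}, a packing is a fractal spray whose generator is the unit ball.

\begin{defn}
The \emph{scaling zeta function} of a packing is $\zeta(s)=\sum_jr_j^s$. Its \emph{tube volume} is $V(\varepsilon)=|\{x\in\bigcup_jB_j:D(x)\le\varepsilon\}|$.
\end{defn}

We need the factorization of \cite{LP} only for real $s$, where both sides may be infinite.

\begin{prop}\label{prop:factor}
For $n-1<s<n$,
\begin{equation}\label{eq:factor}
(n-s)\int_0^\infty V(\varepsilon)\,\varepsilon^{s-n-1}d\varepsilon
=\int_{\bigcup B_j}D^{s-n}dx
=\frac{\kappa_n\,n!}{s(s-1)\cdots(s-n+1)}\,\zeta(s).
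\end{equation}
If the packing is complete and $\zeta(s)<\infty$, then $\dim_HK\le s$.
\end{prop}

\begin{proof}
The first equality is Fubini's theorem. For the second, sum the beta integrals $n\kappa_n\int_0^{r_j}(r_j-t)^{s-n}t^{n-1}dt$. If $\zeta(s)<\infty$, then $V(\varepsilon)=O(\varepsilon^{n-s})$ by Markov's inequality. For a complete packing, the $\varepsilon$-neighbourhood of $K$ has volume $V(\varepsilon)+O(\varepsilon)$. So the upper Minkowski dimension of $K$ is at most $s$.
\end{proof}

Divergent sums will be truncated by weights that lie between two powers.

\begin{defn}
Let $0<\alpha_0\le\alpha_1<1$. An \emph{$(\alpha_0,\alpha_1)$-weight} is a positive function $w$ on $(0,\infty)$ such that $r^{\alpha_0}w(r)$ is nonincreasing and $r^{\alpha_1}w(r)$ is nondecreasing.
\end{defn}

For such a weight and any ball $B$ of radius $r$, the same beta integral gives
\begin{equation}\label{eq:ball}
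\int_Bw(\operatorname{dist}(x,\partial B))\,dx
\le|B|\,w(r)\prod_{k=1}^n\frac{k}{k-\alpha_1}
\le\frac{3n^{\alpha_1}}{1-\alpha_1}\,|B|\,w(r).
\end{equation}
The last step uses $k/(k-\alpha_1)\le\exp(\alpha_1/(k-1))$ for $k\ge2$.

\subsection{Packings by congruent balls}
We use three facts about $\Delta_n$.
\begin{itemize}
\item[(D1)] Disjoint congruent balls inside a cube fill at most the fraction $\Delta_n$ of it.
\item[(D2)] For $r>0$, every bounded measurable set $G$ contains the centres of disjoint balls of radius $r$ whose total volume is at least $\Delta_n|G|$.
\item[(D3)] $\Delta_n\le\frac{n+2}2\,2^{-n/2}$.
\end{itemize}
For (D1), tile space with copies of the cube. For (D2), average over the translates of a periodic packing of density $\Delta'$. This shows that a family with the greatest possible number of centres in $G$ has volume at least $\Delta'|G|$, and $\Delta'$ may be taken arbitrarily close to $\Delta_n$. The estimate (D3) is Blichfeldt's theorem \cite{Bli}.

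\section{The generators in hyperbolic space}\label{sec:gen}

In this section $\{B_j\}$ is a family of at least two disjoint open discs in $\R^2$ with bounded radii. We work in $\HH=\{(X,h):X\in\R^2,\ h>0\}$, whose Laplacian is $\Lap=h^2(\Delta_X+\partial_h^2)-h\partial_h$. Fix
\begin{equation}
\delta=1.28,\qquad\nu=\delta-1,\qquad\beta=\delta-\tfrac12,\qquad\lambda=\delta(2-\delta)<1,
\end{equation}
and put $L=\Lap+\lambda$. For $Y\in\R^2$, the function
\[
P_Y(X,h)=\Bigl(\frac h{|X-Y|^2+h^2}\Bigr)^\delta
\]
is the image of $h^\delta$ under an isometry, so $LP_Y=0$.

\subsection{The distance to a generator}
Let $t_j$ be the signed hyperbolic distance to the hemisphere over $B_j$, negative underneath it. Set
\begin{equation}\label{eq:sigma}
\sigma_j=\sinh t_j=\frac{|X-c_j|^2+h^2-r_j^2}{2r_jh}.
\end{equation}
These are linear functions in the hyperboloid model. With respect to the hyperbolic metric they satisfy the standard identities
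\begin{equation}\label{eq:gram}
\Lap\sigma_j=3\sigma_j,\qquad
|\nabla\sigma_j|^2=1+\sigma_j^2,\qquad
\langle\nabla\sigma_i,\nabla\sigma_j\rangle=\sigma_i\sigma_j-c_{ij},
\end{equation}
where $c_{ij}=(|c_i-c_j|^2-r_i^2-r_j^2)/(2r_ir_j)$. For $i\ne j$, disjointness of the discs gives $c_{ij}\ge1$. The closed half-balls over $B_i$ and $B_j$ do not meet in $\HH$, so also $\sigma_i+\sigma_j>0$.

A compact subset of $\HH$ comes within a given hyperbolic distance of only finitely many half-balls. Hence the two smallest values $\sigma_{(1)}\le\sigma_{(2)}$ among the $\sigma_j$ exist and are continuous functions on $\HH$.

\begin{lemma}\label{lem:triple}
Let $i,j,k$ be distinct. If $\sigma_i=a$ and $\sigma_j=\sigma_k=b$ at some point, then $b^2+2ab\ge1$.
\end{lemma}

\begin{proof}
We may assume that $ab<1$. For $m\ge0$, \eqref{eq:gram} gives
\[
0\le|m\nabla\sigma_i+\nabla\sigma_j+\nabla\sigma_k|^2\le(1+a^2)m^2-4(1-ab)m+4b^2.
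\]
Taking $m=2(1-ab)/(1+a^2)$ yields $(1-ab)^2\le b^2(1+a^2)$, which is the claim.
\end{proof}

\subsection{A pair of tangent generators}
The model for two tangent discs is the pair of half-planes $x<-\frac12$ and $x>\frac12$, where $X=(x,x')$. The analogues of \eqref{eq:sigma} are
\begin{equation}\label{eq:model}
a=\frac{1/2+x}h,\qquad b=\frac{1/2-x}h.
\end{equation}
They satisfy \eqref{eq:gram} with $c_{ij}=1$, and they take all values with $a+b>0$.

\begin{defn}
Let $q(y)=(1+y^2)^{-\beta}$. For $a+b\ge0$, the \emph{pair function} is
\begin{equation}\label{eq:F}
F(a,b)=(a+b)^\nu\Bigl[q\Bigl(\frac{11a-b}{12}\Bigr)+q\Bigl(\frac{11b-a}{12}\Bigr)\Bigr].
\end{equation}
We also set $\cR=\{(a,b):a+b>0,\ \max(a^2,b^2)+2ab\le1\}$.
\end{defn}

Both $F$ and $\cR$ are symmetric in $a$ and $b$. In the coordinates \eqref{eq:model},
\begin{equation}\label{eq:UV}
F=h^\delta(U^{-\beta}+V^{-\beta}),\qquad
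U=(x+\tfrac5{12})^2+h^2,\quad V=(x-\tfrac5{12})^2+h^2.
\end{equation}
Thus $F$ is a constant multiple of the integral of $P_Y$ over the two lines $x=\pm\frac5{12}$, and so $LF=0$. By the chain rule, this says that
\begin{equation}\label{eq:pde}
(1+a^2)F_{aa}+2(ab-1)F_{ab}+(1+b^2)F_{bb}+3aF_a+3bF_b+\lambda F=0.
\end{equation}
We also use coordinates $(t,\rho)$ defined by $a=\sinh t$ and $a+b=e^{-\rho}\cosh t$. Writing $\widetilde F(t,\rho)=F(a,b)$, the same equation becomes
\begin{equation}\label{eq:fermi}
\widetilde F_{tt}+2\tanh t\,\widetilde F_t+\frac{\widetilde F_{\rho\rho}-\widetilde F_\rho}{\cosh^2t}+\lambda\widetilde F=0.
\end{equation}
The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:F}
There is a constant $C_0$ such that, for all $(a,b)\in\cR$ with $a\le b$:
\begin{itemize}
\item[(i)] $F\le C_0(1+a^2)^{-\delta/2}$;
\item[(ii)] $F_{ab}<0$;
\item[(iii)] $F_a>F_b$ if $a<b$;
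\item[(iv)] $F_b<0$ if $b^2+2ab=1$.
\end{itemize}
\end{lemma}

\subsection{Arbitrary families of generators}

\begin{defn}
For $p\in\HH$, let
\begin{equation}\label{eq:u}
u(p)=\max\{F(a,b):(a,b)\in\cR,\ a\le\sigma_{(1)}(p),\ b\le\sigma_{(2)}(p)\}.
\end{equation}
\end{defn}

The set of admissible pairs in \eqref{eq:u} is nonempty, because $\sigma_{(1)}+\sigma_{(2)}>0$. It is bounded, locally uniformly in $p$. Its only missing limit points lie on $a+b=0$, where $F$ vanishes. Hence the maximum is attained, and $u$ is positive and upper semicontinuous. By symmetry, a maximizer can be chosen with $a\le b$. Lemma~\ref{lem:F}(i) then gives
\begin{equation}\label{eq:ubound}
u\le C_0\ \text{ everywhere},\qquad
u\le C_0|\sigma_{(1)}|^{-\delta}\ \text{ where }\sigma_{(1)}<0.
\end{equation}

\begin{theorem}\label{thm:sub}
For each $p\in\HH$ there is a smooth function $v$, defined near $p$, such that $v\le u$, $v(p)=u(p)$ and $Lv(p)\ge0$.
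\end{theorem}

\begin{proof}
Let $(a,b)$ be a maximizer at $p$ with $a\le b$. If $b^2+2ab=1$, a small decrease of $b$ keeps the pair admissible and increases $F$, by Lemma~\ref{lem:F}(iv). Therefore
\begin{equation}\label{eq:interior}
b^2+2ab<1,
\end{equation}
and $(a,b)$ is an interior point of $\cR$. Since $b$ is free to decrease, $F_b(a,b)\ge0$. Number the discs so that $\sigma_1(p)=\sigma_{(1)}(p)$ and $\sigma_2(p)=\sigma_{(2)}(p)$.

\emph{Case 1: $a<\sigma_1(p)$.} Then $F_a=0\le F_b$, so $a=b$ by Lemma~\ref{lem:F}(iii). Both constraints in \eqref{eq:u} are therefore strict, and the constant $v=F(a,b)$ has the required properties.

\emph{Case 2: $a=\sigma_1(p)$ and $b<\sigma_2(p)$.} Here $\sigma_1(p)<\sigma_2(p)$, so $\sigma_{(1)}=\sigma_1$ near $p$. Let $(t_0,\rho_0)$ be the coordinates of $(a,b)$, and put $v=\widetilde F(t_1,\rho_0)$. The pair with coordinates $(t_1,\rho_0)$ is admissible near $p$, so $v\le u$ there. The function $\widetilde F(t_0,\cdot)$ has a local maximum at $\rho_0$. Hence $\widetilde F_\rho=0$ and $\widetilde F_{\rho\rho}\le0$ at $(t_0,\rho_0)$. By \eqref{eq:gram} and \eqref{eq:fermi},
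\[
Lv(p)=\widetilde F_{tt}+2\tanh t_0\,\widetilde F_t+\lambda\widetilde F
=-\widetilde F_{\rho\rho}/\cosh^2t_0\ge0.
\]

\emph{Case 3: $a=\sigma_1(p)$ and $b=\sigma_2(p)$.} By \eqref{eq:interior} and Lemma~\ref{lem:triple}, every other $\sigma_k(p)$ exceeds $b$. Thus $\sigma_1$ and $\sigma_2$ remain the two smallest values near $p$, in some order. Since $F$ and $\cR$ are symmetric, $v=F(\sigma_1,\sigma_2)$ satisfies $v\le u$ there. By \eqref{eq:gram}, \eqref{eq:pde} and Lemma~\ref{lem:F}(ii),
\[
Lv(p)=-2(c_{12}-1)F_{ab}(a,b)\ge0.\qedhere
\]
\end{proof}

\section{The dimension bound for disc packings}\label{sec:plane}

\subsection{Statement of the bound}
The planar result is local, and it concerns the Hausdorff measure $\cH^\delta$ as well as the dimension.

\begin{theorem}\label{thm:plane}
Let $\{B_j\}$ be a family of disjoint open discs with bounded radii, and let $E=\R^2\setminus\bigcup_jB_j$. Then $\cH^{1.28}(E\cap\Omega)>0$ for every open set $\Omega$ that meets $E$.
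\end{theorem}

\subsection{Proof of the bound}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
If there are fewer than two discs, then $E\cap\Omega$ has positive area. Otherwise, apply a similarity so that $0\in E$ and $\Omega$ contains the closed unit disc. Suppose that $\cH^\delta(E\cap\Omega)=0$. We estimate $u(0,h_0)$ from both sides for small $h_0$.

Since $0\in E$, \eqref{eq:sigma} gives $\sigma_j(0,h_0)\ge h_0/(2r_j)\ge ch_0$ for all $j$. Hence
\begin{equation}\label{eq:lower}
u(0,h_0)\ge F(ch_0,ch_0)\ge c'h_0^{\nu}.
\end{equation}

For the upper estimate, let $W_0=\int_{|Y|=1}P_Y\,|dY|$. Then $LW_0=0$ and $W_0\le2\pi h^{-\delta}$. If $|X|^2+h^2=1$, then $|X-Y|\le2h$ on an arc of the unit circle of length $2h$. Consequently
\[
W_0\ge2h(5h)^{-\delta}\ge5^{-\delta}\quad\text{on the unit hemisphere.}
\]

Fix $h_0<1$ and $\eta>0$. Cover the compact set $E\cap\{|X|\le1\}$ by finitely many open discs $B(Y_i,\rho_i)$, $i\ge1$, with $\rho_i<h_0$ and $\sum_i\rho_i^\delta<\eta$. Define
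\[
W_i(X,h)=W_0\Bigl(\frac{X-Y_i}{\rho_i},\frac h{\rho_i}\Bigr),\qquad
W=5^\delta C_0\Bigl(W_0+\sum_{i\ge1}W_i\Bigr)+\eta h.
\]
Then $LW=\eta(\lambda-1)h<0$. Let $G\subseteq\HH$ be the open unit half-ball with the closed half-balls over the covering discs removed. It contains $(0,h_0)$.

We claim that $u\le W$ on $G$. At boundary points with $h>0$, this follows from $u\le C_0$. If $(X,0)$ is a boundary point, then $|X|\le1$ and $X$ lies in no covering disc, so $X$ belongs to some $B_j$. Near such a point $u=O(h^\delta)$, by \eqref{eq:sigma} and \eqref{eq:ubound}, and therefore $u/W\to0$. If the claim were false, the upper semicontinuous function $u/W$ would attain a maximum $M>1$ at some $p\in G$. Take $v$ as in Theorem~\ref{thm:sub}. Then $v-MW$ has the local maximum $0$ at $p$, so
\[
0\le Lv(p)\le M\,LW(p)<0.
\]
This contradiction proves the claim.

Now $\sum_{i\ge1}W_i(0,h_0)\le2\pi h_0^{-\delta}\eta$. Letting $\eta\to0$, we obtain
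\[
u(0,h_0)\le5^\delta C_0W_0(0,h_0)\le2\pi\,5^\delta C_0h_0^\delta.
\]
Since $\delta>\nu$, this contradicts \eqref{eq:lower} as $h_0\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
An open square is not a disjoint union of open discs. So Theorem~\ref{thm:plane} gives $\cH^\delta(K)>0$ when $n=2$.

For $n>2$ we take sections, as Larman did. For each $y\in(0,1)^{n-2}$, the plane $\R^2\times\{y\}$ cuts the packing in a disc packing of a square. The corresponding section $K_y$ thus has $\cH^\delta(K_y)>0$. The inequality $\int^*\cH^\delta(K_y)\,dy\le C\,\cH^{n-2+\delta}(K)$ of \cite[Thm.~7.7]{Mat} gives $\dim_HK\ge n-0.72$. Since this exceeds $n-1$, Proposition~\ref{prop:factor} shows that the exponent of a complete packing is at least $\dim_HK$.
\end{proof}

\section{Extensions and consequences: packings in high dimensions}\label{sec:high}

In this section $n\ge3$ and $\{B_j\}$ is a packing of $Q$. Let $Q_j$ be the axis-parallel cube with centre $c_j$ and side $nr_j$.

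\subsection{The overlap of the enlarged balls}

\begin{lemma}\label{lem:overlap}
For every $(\alpha_0,\alpha_1)$-weight $w$, every $x\in\R^n$ and every $r>0$,
\[
\sum_{j:\ x\in Q_j,\ r_j\ge r}\frac{|B_j|}{|Q_j|}\,w(r_j)\le\frac{2e^3n\Delta_n}{\alpha_0}\,w(r).
\]
\end{lemma}

\begin{proof}
Put $\ell_k=(1+1/n)^kr$, and consider the indices with $x\in Q_j$ and $\ell_k\le r_j<\ell_{k+1}$. The balls $B(c_j,\ell_k)$ are disjoint and lie in the cube with centre $x$ and side $(n+3)\ell_k$. By (D1) there are at most $\Delta_n(n+3)^n/\kappa_n$ of them. Since $|B_j|/|Q_j|=\kappa_nn^{-n}$, these indices contribute at most
\[
e^3\Delta_nw(\ell_k)\le e^3\Delta_n(1+1/n)^{-k\alpha_0}w(r).
\]
Finally, $\sum_{k\ge0}(1+1/n)^{-k\alpha_0}\le(n+1)/\alpha_0$.
\end{proof}

\subsection{A self-improving estimate for the scaling zeta function}
Lemma~\ref{lem:overlap} bounds $\zeta$ by the middle term of \eqref{eq:factor}, and hence by a multiple of $\zeta$. To use this when only the Hausdorff dimension is known, we cut the sum off at the scales of an efficient cover of $K$.

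\begin{theorem}\label{thm:improve}
Let $0<\alpha_0\le\alpha_1<1$, and suppose that
\begin{equation}\label{eq:theta}
\theta:=\frac{6e^3\,n^{1+3\alpha_1}\Delta_n}{\alpha_0(1-\alpha_1)}<1.
\end{equation}
If $\dim_HK<n-\alpha_0$, then $\zeta(n-\alpha_1)<\infty$ and $\dim_HK\le n-\alpha_1$.
\end{theorem}

\begin{proof}
The hypothesis implies that the packing is complete. Fix $N\ge1$ and $\eta>0$. Take the weight $w(r)=\min(r^{-\alpha_1},Nr^{-\alpha_0})$, and put
\[
A=\frac{2e^3n^{1+2\alpha_1}\Delta_n}{\alpha_0},\qquad
A'=\frac{3n^{\alpha_1}}{1-\alpha_1},
\]
so that $AA'=\theta$. Since $K$ is compact and $\cH^{n-\alpha_0}(K)=0$, we can cover $K$ by finitely many open balls $B(x_i,\rho_i)$ with $\rho_i\le\eta$ and
\begin{equation}\label{eq:cover}
A'\sum_i|B(x_i,2\rho_i)|\,w(2\rho_i)\le1.
\end{equation}
The function
\[
g(x)=\max\Bigl\{D(x),\ \max_i\bigl(2\rho_i-|x-x_i|\bigr)\Bigr\}
\]
is $1$-Lipschitz and everywhere positive. Hence the set $J=\{j:g(c_j)\le3r_j\}$ is finite. It contains every $j$ with $r_j\ge\eta$. Let
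\[
S=\sum_{j\in J}|B_j|\,w(r_j)=\int\sum_{j\in J:\ x\in Q_j}\frac{|B_j|}{|Q_j|}\,w(r_j)\,dx.
\]

If $j\in J$ and $x\in Q_j$, then $g(x)\le(3+\frac12n^{3/2})r_j\le n^2r_j$. All the $Q_j$ lie in $Q'=[-n,n]^n$. Lemma~\ref{lem:overlap}, applied with $r=g(x)/n^2$, therefore gives
\begin{equation}\label{eq:S}
S\le A\int_{Q'}w(g(x))\,dx.
\end{equation}
Apart from the null set $K$, the domain of integration has three parts.
\begin{itemize}
\item On $Q'\setminus\overline Q$ we have $w(g)\le\operatorname{dist}(x,\partial Q)^{-\alpha_1}$. This part contributes at most a finite constant $C_1=C_1(n,\alpha_1)$.
\item On the balls $B_j$ with $j\in J$ we have $w(g)\le w(D)$. By \eqref{eq:ball}, they contribute at most $A'S$.
\item If $x\in B_j$ and $j\notin J$, then $g(x)>2r_j>D(x)$. So, for some $i$, the point $x$ lies in $B(x_i,2\rho_i)$ and $g(x)$ is its distance to the boundary of that ball. By \eqref{eq:ball} and \eqref{eq:cover}, these points contribute at most $1$.
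\end{itemize}
Thus $S\le\theta S+A(C_1+1)$. As $S$ is finite, $S\le A(C_1+1)/(1-\theta)$. This bound does not depend on $\eta$ or $N$. Letting $\eta\to0$ and then $N\to\infty$ gives $\zeta(n-\alpha_1)<\infty$. The bound on $\dim_HK$ follows from Proposition~\ref{prop:factor}.
\end{proof}

\begin{cor}\label{cor:upper}
For all sufficiently large $n$, one has $d_n\ge n-125\,n\Delta_n$.
\end{cor}

\begin{proof}
We have $6e^3<121$, and $\Delta_n$ decays exponentially by (D3). So for large $n$, Theorem~\ref{thm:improve} applies to both of the pairs
\[
(\alpha_0,\alpha_1)=(125\,n\Delta_n,\ 2/n)\qquad\text{and}\qquad(\alpha_0,\alpha_1)=(1/n,\ 4/5).
\]
Suppose that $\dim_HK<n-125\,n\Delta_n$. The first pair gives $\dim_HK\le n-2/n$, and the second then gives $\dim_HK\le n-4/5$. This contradicts Theorem~\ref{thm:low}.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{A packing with small exponent}
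Together with Theorem~\ref{thm:low} and Corollary~\ref{cor:upper}, the next result completes the proof of Theorem~\ref{thm:high}.

\begin{prop}
For every $n\ge2$, one has $e_n\le n-\Delta_n/9$.
\end{prop}

\begin{proof}
At stage $k=0,1,2,\dots$ we insert balls of radius $4^{-k}$. Let $G_k$ be the set of points of $Q$ at distance at least $4^{-k}$ from $\partial Q$ and from all earlier balls. By (D2), we can choose disjoint balls of radius $4^{-k}$, centred in $G_k$, with total volume $m_k\ge\Delta_n|G_k|$.

Let $v_k=1-\sum_{j<k}m_j$ be the volume left uncovered before stage $k$. An uncovered point lies in $G_k$, or within $4^{-k}$ of $\partial Q$, or in a shell of width $4^{-k}$ around an earlier ball. Hence
\begin{equation}\label{eq:vk}
v_k\le\frac{m_k}{\Delta_n}+2n\,4^{-k}+\sum_{j<k}m_j\bigl((1+4^{j-k})^n-1\bigr).
\end{equation}
By convexity, $(1+4^{-l})^n-1\le4^{1-l}(5/4)^n$ for $l\ge1$. By (D3),
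\[
(5/4)^n\Delta_n\le\tfrac{n+2}2\,(25/32)^{n/2}<2,
\]
the middle expression being largest at $n=6$.

Put $z=1+\Delta_n/5\le6/5$, so that $\sum_{l\ge1}z^l4^{1-l}\le2$. Let $M_N=\sum_{k\le N}z^km_k$ and $S_N=\sum_{k\le N}z^kv_k$. Multiplying \eqref{eq:vk} by $z^k$ and summing gives
\[
S_N\le5M_N/\Delta_n+3n.
\]
Since $m_k=v_k-v_{k+1}$, summation by parts gives
\[
M_N\le1+(1-1/z)S_N\le1+3n+M_N/z.
\]
So $M_N$ and $S_N$ are bounded. It follows that $v_k\to0$, so the packing is complete. Moreover, $\zeta(s)=\kappa_n^{-1}\sum_km_k4^{k(n-s)}$ is finite when $4^{n-s}=z$. Finally, $\log z/\log4\ge\Delta_n/(6\log4)\ge\Delta_n/9$.
\end{proof}

\subsection{Round carpets and limit sets}
Let $\Lambda$ be the complement in the Riemann sphere of at least three disjoint open round discs. Move $\infty$ into one of the discs, and let $\Omega$ be the complement of its closure. The connected set $\Omega$ contains at least two of the remaining discs, so it meets $\Lambda$. Theorem~\ref{thm:plane} gives $\cH^{1.28}(\Lambda)>0$.

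This applies to every round Sierpi\'nski carpet. It also applies to the limit set of every hyperbolic $3$-manifold whose convex core has nonempty interior and nonempty totally geodesic boundary.

\section{Some remarks on what remains open}\label{sec:rem}

\begin{remark}
About $0.026$ separates Theorem~\ref{thm:plane} from the Apollonian value. The function $u$ uses a third disc only through Lemma~\ref{lem:triple}, and we do not expect a function of two distances to be sharp. A natural next step is to express the Patterson--Sullivan eigenfunction of the Apollonian packing through the three smallest $\sigma_j$ and to repeat the proof of Theorem~\ref{thm:sub}. This needs the analogue of Lemma~\ref{lem:F}(ii) for that eigenfunction, which we have not proved.
\end{remark}

\begin{remark}
The factor $n$ in Theorem~\ref{thm:high} enters in Lemma~\ref{lem:overlap}, where each range $[r,2r]$ of radii is split into about $n$ classes of nearly congruent balls. We do not know whether $(n-d_n)/\Delta_n$ is bounded.
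\end{remark}

\appendix
\section{The properties of the pair function}\label{app}

We prove Lemma~\ref{lem:F} in the coordinates \eqref{eq:model}, with $U$ and $V$ as in \eqref{eq:UV}. Recall that $\nu=0.28$ and $\beta=0.78$. We have
\[
e^{2\rho}=\frac{1+a^2}{(a+b)^2}=(x+\tfrac12)^2+h^2.
\]
So the hypotheses of the lemma say that $x\le0$ and $\rho\ge0$, and $b^2+2ab=1$ means $\rho=0$. Put $y=-x-\frac5{12}\ge-\frac5{12}$. Then
\begin{equation}\label{eq:Ulower}
V\ge U=e^{2\rho}-\tfrac1{144}+\tfrac y6\ge\tfrac{143}{144}+\tfrac y6\ge\tfrac{133}{144}.
\end{equation}

\begin{proof}[Proof of \textup{(i)}]
By \eqref{eq:Ulower}, $V\ge U\ge\frac12e^{2\rho}$. Since $2\beta\ge\delta$, we get $F\le4(he^{-\rho})^\delta=4(1+a^2)^{-\delta/2}$.
\end{proof}

\begin{proof}[Proof of \textup{(ii)}]
Differentiating \eqref{eq:F} gives
\[
F_{ab}=h^{\delta+2}\bigl[U^{-\beta}Z(y,U)+V^{-\beta}Z(x-\tfrac5{12},V)\bigr],
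\]
where
\[
Z(\xi,T)=-\nu(1-\nu)+\frac{5\nu\beta}3\,\frac\xi T
+\frac{11}{144}\Bigl(\frac{2\beta}T-4\beta(\beta+1)\frac{\xi^2}{T^2}\Bigr).
\]
Inserting the values of $\nu$ and $\beta$, we find
\[
Z(\xi,T)\le-0.2016+\frac{143}{1200\,T}+0.364\,\frac\xi T-0.424\,\frac{\xi^2}{T^2}.
\]
If $\xi\le0$ and $T\ge\frac{133}{144}$, then $Z\le-0.2016+0.13<0$. If $T\ge\frac{143}{144}$, then for every $\xi$,
\[
Z\le-0.2016+0.12+\frac{0.364^2}{4\cdot0.424}<-0.2016+0.12+0.08<0.
\]
By \eqref{eq:Ulower}, each of the two terms of $F_{ab}$ falls under one of these cases.
\end{proof}

\begin{proof}[Proof of \textup{(iii)}]
We have $\partial_a-\partial_b=h\partial_x$, and $a<b$ means $x<0$. Also
\[
\partial_xF=2\beta h^\delta\bigl[(\tfrac5{12}+|x|)V^{-\beta-1}-(\tfrac5{12}-|x|)U^{-\beta-1}\bigr].
\]
This is positive if $|x|\ge\frac5{12}$. If $0<|x|<\frac5{12}$, use $V=U+\frac53|x|$ to get
\[
(\beta+1)\log\frac VU\le1.78\cdot\frac53\cdot\frac{144}{133}\,|x|<\frac{24}5|x|
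\le\log\frac{5/12+|x|}{5/12-|x|}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of \textup{(iv)}]
We have $\partial_\rho=(x+\frac12)\partial_x+h\partial_h=-(a+b)\partial_b$, so we must show that $\partial_\rho F>0$ when $\rho=0$. On that curve,
\[
\partial_\rho U=U+\tfrac{143}{144},\qquad
\partial_\rho V=V+\tfrac{23}{144},\qquad
11U-V=\tfrac{665}{72}.
\]
Since $\delta-\beta=\frac12$, it follows that
\[
h^{-\delta}\partial_\rho F
=U^{-\beta}\Bigl(\frac12-\frac{143\beta}{144\,U}\Bigr)+V^{-\beta}\Bigl(\frac12-\frac{23\beta}{144\,V}\Bigr).
\]
Put $\tau=V/U\ge1$, so that $1/U=\frac{72}{665}(11-\tau)$. Then $66500\,h^{-\delta}U^\beta\partial_\rho F$ is exactly
\[
\Phi(\tau)=5577\,\tau-28097+(34147\,\tau-9867)\,\tau^{-1.78}.
\]
For $1\le\tau\le1.03$, we have $\Phi\ge-22520+24280/1.03^2>0$. For $\tau\ge1.03$,
\[
\Phi''(\tau)=1.78\,\tau^{-3.78}(26634.66\,\tau-27430.26)>0,
\]
so on this range $\Phi$ lies above its tangent at $\tau=1.9$. The number $\omega=1.9^{-1.78}=0.31902\ldots$ lies between $0.3190$ and $0.3191$. Therefore
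\[
\Phi(1.9)=55012.3\,\omega-17500.7>48,\qquad
\Phi'(1.9)=5577-(17390.83\ldots)\,\omega\in(0,30).
\]
Hence $\Phi(\tau)>48-0.9\cdot30>0$ for all $\tau\ge1.03$.
\end{proof}

\begin{thebibliography}{McM}

\bibitem[Bli]{Bli} H. F. Blichfeldt, The minimum value of quadratic forms, and the closest packing of spheres, \emph{Math. Ann.} \textbf{101} (1929), 605--608.

\bibitem[Boy]{Boy} D. W. Boyd, The residual set dimension of the Apollonian packing, \emph{Mathematika} \textbf{20} (1973), 170--174.

\bibitem[Egg]{Egg} H. G. Eggleston, On closest packing by equilateral triangles, \emph{Proc. Cambridge Philos. Soc.} \textbf{49} (1953), 26--30.

\bibitem[KL]{KL} G. A. Kabatiansky and V. I. Levenshtein, Bounds for packings on a sphere and in space, \emph{Problems Inform. Transmission} \textbf{14} (1978), 1--17.

\bibitem[Kla]{Kla} B. Klartag, Lattice packing of spheres in high dimensions using a stochastically evolving ellipsoid, arXiv:2504.05042.

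\bibitem[LP]{LP} M. L. Lapidus and E. P. J. Pearse, Tube formulas and complex dimensions of self-similar tilings, \emph{Acta Appl. Math.} \textbf{112} (2010), 91--136. arXiv:math/0605527.

\bibitem[La1]{La1} D. G. Larman, On the exponent of convergence of a packing of spheres, \emph{Mathematika} \textbf{13} (1966), 57--59.

\bibitem[La2]{La2} D. G. Larman, A note on the Besicovitch dimension of the closest packing of spheres in $R_n$, \emph{Proc. Cambridge Philos. Soc.} \textbf{62} (1966), 193--195.

\bibitem[La3]{La3} D. G. Larman, On the Besicovitch dimension of the residual set of arbitrarily packed disks in the plane, \emph{J. London Math. Soc.} \textbf{42} (1967), 292--302.

\bibitem[Mat]{Mat} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge Univ. Press, Cambridge, 1995.

\bibitem[McM]{McM} C. T. McMullen, Hausdorff dimension and conformal dynamics, III: Computation of dimension, \emph{Amer. J. Math.} \textbf{120} (1998), 691--721.

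\bibitem[Mel]{Mel} Z. A. Melzak, Infinite packings of disks, \emph{Canad. J. Math.} \textbf{18} (1966), 838--852.

\bibitem[Miy]{Miy} Y. Miyamoto, Volumes of hyperbolic manifolds with geodesic boundary, \emph{Topology} \textbf{33} (1994), 613--629.

\bibitem[Sle]{Sle} D. Slepian, The one-sided barrier problem for Gaussian noise, \emph{Bell System Tech. J.} \textbf{41} (1962), 463--501.

\bibitem[Su1]{Su1} D. Sullivan, Entropy, Hausdorff measures old and new, and limit sets of geometrically finite Kleinian groups, \emph{Acta Math.} \textbf{153} (1984), 259--277.

\bibitem[Su2]{Su2} D. Sullivan, Related aspects of positivity in Riemannian geometry, \emph{J. Differential Geom.} \textbf{25} (1987), 327--351.

\bibitem[VW]{VW} P. Vytnova and C. Wormell, Hausdorff dimension of the Apollonian gasket, \emph{Invent. Math.} \textbf{239} (2025).

\bibitem[Wil]{Wil} J. B. Wilker, Open disk packings of a disk, \emph{Canad. Math. Bull.} \textbf{10} (1967), 395--415.

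\end{thebibliography}
\end{document}
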